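\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{MainRes}{Main Result}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Def}{Definition}
\newtheorem{Exa}{Example}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\op}[1]{\textit{#1}}
\title{Near-Linear-Time Tight Cut Decomposition\\ and P\'olya's Permanent Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A cut of a graph is tight if every perfect matching crosses it exactly once. Contracting the sides of tight cuts reduces a matching covered graph to a unique list of bricks and braces.

This decomposition governs the perfect matching polytope, the matching lattice and Pfaffian orientations. The published algorithms for it take at least quadratic time.

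Our main result is a deterministic algorithm that computes it in $O(m\log^3 n)$ time from one perfect matching, and in linear time on bipartite graphs. It adapts to matchings the safe-alternating depth-first search of Comin and Rizzi, in which one traversal does the work of a search from every vertex.

The dimension of the perfect matching polytope is obtained within the same bound. With randomization, the complexity of P\'olya's permanent problem and of detecting an even directed cycle drops from the cubic bound of Robertson, Seymour and Thomas to near-linear, again once a perfect matching is known.
\end{abstract}

\section{Introduction}
A connected graph is \emph{matching covered} if each edge lies in a perfect matching. A cut of such a graph is \emph{tight} if every perfect matching has exactly one edge in it. If both sides have more than one vertex, then contracting either side gives a smaller matching covered graph. Repeating this as long as possible is a \emph{tight cut decomposition}. The final graphs are called \emph{braces} if bipartite and \emph{bricks} otherwise. Lov\'asz~\cite{Lov} proved that their list is unique up to parallel edges. The number of bricks determines the dimension of the perfect matching polytope~\cite{ELP}.

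Polynomial algorithms go back to~\cite{ELP,Lov}. They need to know for which pairs $x,y$ the graph $G-x-y$ has a perfect matching. With $n$ vertices and $m$ edges, this costs one Edmonds search per vertex, hence $O(nm)$ time~\cite{CC}, or a randomized inversion of an $n\times n$ matrix~\cite{RV,Che}. To our knowledge, no subquadratic bound has been published even for recognizing bricks. The gap has become conspicuous now that a perfect matching itself is reported to be computable in almost-linear time~\cite{OAI}.

Comin and Rizzi~\cite{CR} removed a similar factor $n$ from Update Games, where one attractor per vertex used to be computed. Their depth-first search postpones each step that depends on several branches until it backtracks to the lowest common ancestor (LCA) of those branches. A single tree then holds all the searches that are needed, nested in one another. Their components are \emph{safe}: connectivity is certified without leaving the component.

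In this work we carry that plan over from games to alternating paths. We postpone blossom steps to the LCA, and inside the nested blossoms we grow subgraphs that certify their own structure. The new difficulty is that two paths may be useful together although neither is useful alone. We resolve it with virtual edges, which record the effect of a path before the path is added.

Our main application is P\'olya's question: can some entries of a given $0/1$ matrix be negated so that the determinant equals the original permanent? Equivalently, does a given bipartite graph have a Pfaffian orientation? The problem is polynomially equivalent to deciding whether a digraph has an even directed cycle~\cite{VY}. It was solved by McCuaig~\cite{McC} and by Robertson, Seymour and Thomas~\cite{RST}, whose algorithm takes $O(n^3)$ time. Hua, Li, Park and Saranurak~\cite{HLPS} addressed one bottleneck on the way to near-linear time, the listing of minimum separators that leave three components. We know of no earlier subquadratic algorithm for the whole problem.

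\subsection{Results and Organization}
An edge is \emph{allowed} if it lies in a perfect matching. The \emph{matching covered components} of $G$ are the connected components of the subgraph of allowed edges.

\begin{MainRes}
Given a graph $G$ and a perfect matching of it, a tight cut decomposition of every matching covered component can be computed deterministically in $O(m\log^3 n)$ total time. The output consists of the tree of the cuts and of all bricks and braces, as simple graphs. If $G$ is bipartite, the time is $O(m)$.
\end{MainRes}

Sections~\ref{sec:dfs} and~\ref{sec:safe} develop the tools, with one data structure deferred to Appendix~\ref{app}. Section~\ref{sec:tight} gives the decomposition algorithm.

\begin{Cor}
Given a perfect matching, the dimension of the perfect matching polytope can be computed deterministically in $O(m\log^3 n)$ time.
\end{Cor}
\begin{proof}
A matching covered component with $n_i$ vertices, $m_i$ edges and $b_i$ bricks contributes $m_i-n_i+1-b_i$ to the dimension~\cite{ELP}.
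\end{proof}

\begin{Cor}\label{cor:polya}
Each of the following takes $O((m+n)\log^3 n)$ time, with error probability at most $1/n$:
\begin{enumerate}
\item given a bipartite graph and a perfect matching, to find a Pfaffian orientation or report that there is none;
\item to decide whether a digraph has a directed cycle of even length.
\end{enumerate}
\end{Cor}
This is proved in Section~\ref{sec:polya}.

\subsection{Notation and Preliminaries}
The input graph is simple, $M$ is its given perfect matching, and $\mu(x)$ is the mate of $x$. For a vertex set $Z$, $N(Z)$ is the set of its neighbours outside $Z$, and $\vol(Z)$ is the sum of its degrees. The vertex sets of the matching covered components are the \emph{elementary components}; a graph with only one is \emph{elementary}. A graph is \emph{factor-critical} if deleting any one vertex leaves a graph with a perfect matching, and \emph{bicritical} if deleting any two does. A \emph{barrier} is a set $T$ such that $G-T$ has exactly $|T|$ odd components. We use the following classical facts~\cite{LP,ELP,Lov}.

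\begin{description}
\item[(F1)] Every perfect matching matches a barrier $T$ bijectively to the odd components of $G-T$. For $x\ne y$, the graph $G-x-y$ has no perfect matching if and only if some barrier contains $x$ and $y$.
\item[(F2)] In an elementary graph, write $x\sim y$ if $x=y$ or $G-x-y$ has no perfect matching. This is an equivalence relation, whose \emph{classes} form the \emph{canonical partition}. For each class $S$, the graph $G-S$ has exactly $|S|$ components, all factor-critical.
\item[(F3)] Bricks are exactly the $3$-connected bicritical graphs.
\item[(F4)] A bipartite graph with a perfect matching is encoded by a digraph $D$: a vertex $z$ stands for a matching edge $z^-z^+$, and an arc $x\to y$ for an edge $x^+y^-$. The graph is matching covered if and only if $D$ is strongly connected. It is a brace if and only if, moreover, $D-z$ is strongly connected for every $z$.
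\end{description}

A single vertex is a \emph{blossom}, and is its own \emph{base}. A larger blossom is the union of disjoint blossoms $X_0,\dots,X_{2k}$, its \emph{children}, joined in this cyclic order by edges. The edge between $X_{2i-1}$ and $X_{2i}$ is in $M$ and joins their bases; these two are \emph{partners}. The other cycle edges are not in $M$. The base is that of $X_0$. Blossoms are factor-critical. Each vertex of a blossom is joined to the base by a standard even alternating path, which contains the base of every sub-blossom that it meets. This path can be listed in time linear in the number of those sub-blossoms.

In a rooted digraph, $\Dom(z)$ is the set of vertices $x$ such that every path from the root to $x$ contains $z$. These sets are the subtrees of the \emph{dominator tree}, which is computable in linear time~\cite{Buc}.

\section{Nested Depth-First Search}\label{sec:dfs}
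\subsection{Key Idea and Description}
An Edmonds search from $\mu(s)$ in $G-s$ finds a barrier containing $s$. We want every recursive call of one search to deliver such a barrier. The following rule, the analogue of the rule for universal vertices in~\cite{CR}, achieves this.

\begin{center}\fbox{\parbox{.9\textwidth}{
\textbf{Postponement Rule.} An edge between two outer vertices is pushed on the ready stack of their LCA in the recursion tree. Its blossom is formed only when the search is back in that call.}}\end{center}

All vertices start \emph{white}. We call $\op{Visit}(s)$ on a white vertex $s$ as long as there is one.

\begin{tabbing}
99\quad\=\quad\=\quad\=\quad\=\kill
\textbf{Procedure} $\op{Visit}(s)$\\
1\>make $s$ \emph{inner} and $\mu(s)$ \emph{outer}; $B_s\gets\{\mu(s)\}$; $L_s\gets$ the edges leaving $\mu(s)$;\\
2\>\textbf{while} $L_s$ or $\op{rSt}[s]$ is nonempty:\\
3\>\>\textbf{if} $L_s$ is nonempty, remove an edge $(x,y)$ from it, and:\\
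4\>\>\>\textbf{if} $y$ is white, set $\pi(y)\gets x$ and call $\op{Visit}(y)$;\\
5\>\>\>\textbf{else if} $y$ is outer, push $xy$ on $\op{rSt}[\gamma]$, where $\gamma$ is the deepest active call\\
\>\>\>\>during which $y$ was discovered (if there is none, do nothing);\\
6\>\>\textbf{else} pop $xy$ from $\op{rSt}[s]$, and if $x,y$ lie in different maximal blossoms:\\
7\>\>\>climb from both to $B_s$, moving from $B_t$ to $t$ to the maximal blossom of $\pi(t)$;\\
8\>\>\>let $B_s$ be the blossom formed by this cycle;\\
9\>\>\>make its inner vertices outer, and add the edges leaving them to $L_s$.
\end{tabbing}

At line~7, every maximal blossom discovered during $\op{Visit}(s)$, except $B_s$, lies within a single child call. By line~5, either one end of $xy$ is in $B_s$ or the ends belong to different child calls. So the two climbs meet only in $B_s$, and line~8 does form a blossom. With union--find for maximal blossoms and binary search for $\gamma$, the total time is $O(m\log n)$. From now on $B_s$ denotes its final value.

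\subsection{Graph Structures}
Let $W_s$ be the set of white vertices just before $\op{Visit}(s)$. Let $V_s$ be the set of vertices discovered during that call, and $I_s\subseteq V_s$ the set of those that are inner when it returns.

\begin{Lem}\label{lem:nested}
$V_s$ is the disjoint union of $I_s$ and the blossoms $B_t$, $t\in I_s$. Each of these blossoms is a component of $G[W_s]-I_s$. In particular, $I_s$ is a barrier of $G[W_s]$.
\end{Lem}
\begin{proof}
$B_t$ grows only in $\op{Visit}(t)$, and later it is swallowed only together with $t$. This gives the first claim. When $\op{Visit}(s)$ returns, every outer vertex of $V_s$ has been scanned and so has no white neighbour. Let $x,y\in V_s$ be adjacent and outer at that time, with $x$ made outer no earlier than $y$. Scanning $(x,y)$ pushed it on the ready stack of $s$ or of a descendant call. That stack has been emptied, so $x$ and $y$ share a blossom.
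\end{proof}

Define a digraph on $I_s$, with an arc $t\to t'$ whenever $B_t$ is adjacent to $t'$. The edges $\pi(t)t$ show that every vertex is reachable from $s$. Let $S_s$ be the set of vertices that reach $s$, which is thus the strong component of $s$. For $t\in S_s$, form $G_t$ from $G[B_t]$ by adding a vertex $r$ adjacent to $N(S_s)\cap B_t$ and matched to $\mu(t)$. Let $C_t$ be the elementary component of $r$ in $G_t$.

\begin{Lem}\label{lem:comp}
If $s$ is the first vertex discovered in its elementary component, then that component is $S_s\cup\bigcup_{t\in S_s}(C_t-r)$.
\end{Lem}
\begin{proof}
The component lies in $W_s$, and so does every alternating cycle meeting it. We may therefore work in $G[W_s]$. By (F1) and factor-criticality, an edge from $B_t$ to $t'\in I_s$ is allowed exactly when $t$ and $t'$ are in the same strong component. No other edge at $I_s$ is allowed. Hence, for $t\in S_s$, the perfect matchings of $G[W_s]$ induce exactly those of $G_t$. It follows that no allowed edge leaves the stated set, and that each of its vertices is joined to $S_s$ by allowed edges. Finally, an alternating cycle through an edge from $B_t$ to $t'\neq t$ also uses $t\mu(t)$. So $S_s$ lies in one elementary component.
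\end{proof}

We go through the calls $s$ in opening order and apply Lemma~\ref{lem:comp} whenever $s$ is not yet assigned to a component. A backward search finds $S_s$ and the edges at the vertices $r$ in $O(\vol(S_s)\log n)$ time. It only needs the maximal blossom containing a given vertex when $\op{Visit}(s)$ returned, which jump pointers in the forest of blossoms provide. The computation of one set $C_t$ is called a \emph{run} on $B_t$.

\begin{Lem}\label{lem:order}
If there are runs on both $B_{t'}$ and $B_t$, and $B_{t'}\subsetneq B_t$, then the run on $B_t$ comes first.
\end{Lem}
\begin{proof}
Let $t\in S_s$ and $t'\in S_{s'}$. As $\mu(t')$ is not the base of $B_t$, we have $t'\in B_t$. So $t'$ is discovered during both calls, is inner when $s'$ returns, and is outer when $s$ returns. Hence $s'$ is a proper descendant of $s$.
\end{proof}

\section{Safe Subgraphs}\label{sec:safe}
In this section $J$ is a graph with a perfect matching $M$ and a vertex $r$ such that $K=V(J)-r$ is a blossom with base $\mu(r)$. We compute the elementary component $C$ of $r$.

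We grow a multigraph $H$, starting from the edge $r\mu(r)$. Its edges are either \emph{absorbed} edges of $J$ or \emph{virtual} edges. Let $J^+$ be $J$ plus the virtual edges. A blossom in $K$ is \emph{touched} if it meets $V(H)$.

\begin{Def}
$H$ is \emph{safe} if the following hold.
\begin{description}
\item[(s1)] $H$ is elementary and contains the $M$-edge of each of its vertices.
\item[(s2)] Every barrier of $J$ is a barrier of $J^+$.
\item[(s3)] $V(H)\subseteq C$.
\item[(s4)] Every touched blossom has its base in $H$.
\end{description}
\end{Def}

An \emph{ear} is an alternating path of unabsorbed edges of $J$, with two distinct ends in $H$ and no other vertex in $H$. Its first and last edges are not in $M$. Below, classes and $\sim$ refer to $H$.

\begin{Exa}
Let $H$ be the hexagon $123456$, with classes $\{1,3,5\}$ and $\{2,4,6\}$. Neither chord $13$ nor chord $24$ is allowed when added alone. But adding $13$ splits the second class into $\{2\}$ and $\{4,6\}$, after which $24$ is allowed. So an ear with equivalent ends cannot be ignored.
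\end{Exa}

\subsection{Virtual Edges}
\begin{Lem}\label{lem:virtual}
Let $H$ be safe, and let $R$ be an ear with ends $u,v$. Adding a virtual edge $uv$ keeps $H$ safe. If $u\not\sim v$, then $V(R)\subseteq C$.
\end{Lem}
\begin{proof}
For the first claim only (s2) is in question. Suppose that $u$ and $v$ lie in different odd components $K_u,K_v$ of $J^+-T$, for a barrier $T$. As $H$ is elementary, some perfect matching of $H$ has an edge leaving $K_u$. Extend it to $J^+$ by the $M$-edges outside $H$. By (F1) the result has no second edge leaving $K_u$. So the unique $M$-edge leaving $K_u$ belongs to $H$, and likewise for $K_v$.

Thus $R$ leaves $K_u$ by a non-matching edge into $T$. Whenever it reaches $T$ in this way, it next enters an odd component by that component's $M$-edge. It can leave that component only by a non-matching edge into $T$. So $R$ enters $K_v$ by an edge of $H$, a contradiction.

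If $u\not\sim v$, combine a perfect matching of $H-u-v$, the non-matching edges of $R$, and $M$ elsewhere. This shows that every edge of $R$ is allowed in $J^+$. By (s2) and (F1), it is allowed in $J$.
\end{proof}

A class $S$ \emph{separates} $u$ and $v$ if they lie in different components of $H-S$. Write $u\approx v$ if $u\sim v$ and no class separates them. This is an equivalence relation. The next statement is proved in Appendix~\ref{app}.

\begin{Prop}\label{prop:ds}
Starting from one edge, the classes of $H$ can be maintained, with explicit identifiers, under the following operations, which keep $H$ elementary:
\begin{itemize}
\item $\op{Link}(u,v)$ adds an edge $uv$; this splits every class that separates $u$ and $v$;
\item $\op{Path}$ adds an alternating path with new interior vertices, matched along it, between the ends of an existing edge $uv$ with $u\not\sim v$;
\item $\op{Test}(u,v)$ decides whether $u\approx v$.
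\end{itemize}
With $h\le n^{O(1)}$ edges in the end and $q$ tests, the time is $O(h\log^3n+q\log^2n)$. Vertices change identifier $O(h\log n)$ times in total. A relation $u\approx v$ persists as long as neither vertex changes identifier.
\end{Prop}

\subsection{Anchors}
Give each untouched blossom $X\subseteq K$, singletons included, a pointer. If its parent is untouched, $X$ points to the parent. Otherwise, by (s4) and (s1), $X$ has an untouched partner $X'$. Then $X$ points to the vertex at the far end of the non-matching cycle edge of $X'$; we call this pointer a \emph{jump}.

Successive jumps go round the parent's cycle in one direction until they land in a touched child. After that the pointers stay inside this child. So the pointers lead from any vertex $x$ to a vertex of $H$, its \emph{anchor} $\alpha(x)$, and they jump from each pair of partners at most once. For $x\in V(H)$ we put $\alpha(x)=x$. We store the pointers in dynamic trees~\cite{ST}, which return the anchor, or any given position on a pointer path, in $O(\log n)$ amortized time.

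\begin{Lem}\label{lem:anchor}
If an unabsorbed edge $xy$ has $\alpha(x)\ne\alpha(y)$, then there is an ear between these anchors whose addition preserves (s4). Finding it and updating the pointers takes $O((1+k)\log n)$ amortized time, where $k$ counts the newly touched blossoms and their children.
\end{Lem}
\begin{proof}
Shrink the maximal untouched blossoms. A jump from $X$ then stands for the $M$-edge $XX'$ followed by a non-matching edge. So the pointer paths of $x$ and $y$ describe alternating paths to their anchors. The pointer paths are disjoint, since their roots differ.

Traverse both backwards from the anchors, in lockstep. Stop as soon as some maximal untouched $X$ has been seen on one and its partner on the other. The two parts up to $X$ and $X'$ then form an ear through $XX'$. If this never happens, then $xy\notin M$, and the two whole paths with $xy$ form an ear. Expand the shrunken blossoms by their standard paths, which preserves (s4).

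All untouched blossoms on the retained parts become touched, and this pays for the traversal. Only newly touched blossoms and their children change pointers.
\end{proof}

\subsection{Description of a Run}
Maintain a spanning forest of the unabsorbed edges. By~\cite{HDT}, an edge update costs $O(\log^2 n)$ amortized time and changes $O(1)$ forest edges. Keep the Euler tour of each tree in a balanced search tree, with one occurrence of each vertex of $H$ flagged. Two vertices are \emph{consecutive} if their flags are cyclically adjacent in a tour.

We keep a work list that contains all consecutive pairs $a\not\approx a'$. By Proposition~\ref{prop:ds}, it suffices to add $O(1)$ pairs for each forest change, new flag or change of identifier. While the list is nonempty, inspect one of its pairs $a,a'$:
\begin{description}
\item[(r1)] If it is no longer consecutive, or if $a\approx a'$, discard it and take the next pair.
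\item[(r2)] Otherwise bisect the tour from $a$ to $a'$. With $O(\log n)$ tests, this finds an unabsorbed edge whose ends have anchors $u\not\approx v$.
\item[(r3)] If $u\sim v$, add a virtual edge $uv$. If $u\not\sim v$, absorb the ear of Lemma~\ref{lem:anchor}. A one-edge ear is added by $\op{Link}$; a longer one by a virtual $\op{Link}(u,v)$ followed by $\op{Path}$.
\end{description}

\begin{Lem}\label{lem:run}
The run ends with $V(H)=C$, and every class of $H$ is then a barrier of $J^+$. Apart from the costs in Lemma~\ref{lem:anchor}, it takes $O(\vol_J(C)\log^3 n)$ amortized time.
\end{Lem}
\begin{proof}
$H$ stays safe by Lemmas~\ref{lem:virtual} and~\ref{lem:anchor}. Each execution of (r3) splits a class or absorbs an edge inside $C$. So $h=O(\vol_J(C))$ and $q=O(h\log n)$, which gives the time bound.

At the end, any two vertices of $H$ joined by a path of unabsorbed edges are $\approx$-equivalent. Fix a class $S$. Each component $Y$ of $J-V(H)$ is even by (s1). Its neighbours lie all in $S$ or all in one component of $H-S$. The same is true of the ends of an unabsorbed edge within $V(H)$. Hence $S$ is a barrier of $J^+$, and each $Y$ attached to $S$ is an even component of $J^+-S$. By (F1), no edge leaving $V(H)$ is allowed. Together with (s3), this gives $V(H)=C$.
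\end{proof}

\begin{Prop}\label{prop:partition}
The matching covered components of $G$ and their canonical partitions can be computed in $O(m\log^3 n)$ time.
\end{Prop}
\begin{proof}
\emph{Elementary components.} Perform the runs of Section~\ref{sec:dfs} with one shared pointer forest and one shared spanning forest. When the run on $B_t$ starts, $B_t$ has never been touched. Indeed, by Lemma~\ref{lem:order} an earlier run meeting it was on a larger blossom, and (s4) would have put $\mu(t)$ in an earlier component. So each blossom becomes touched at most once, and all pointer updates, including those at the start of a run, cost $O(n\log n)$.

The spanning forest must be disconnected from the outside of $B_t$. Attach each edge to the smallest blossom containing both its ends, and omit edges that have none. Before the run, delete the edges attached to proper ancestors of $B_t$, climbing until an ancestor already cleared. By Lemma~\ref{lem:order}, no later run needs them. The edges at $r$ are inserted for the run only. The volumes $\vol_{G_t}(C_t)$ sum to $O(m)$, so Lemmas~\ref{lem:comp} and~\ref{lem:run} give all elementary components in the stated time.

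\emph{The canonical partition of an elementary graph $F$.} Pick $ab\in M$. Form $J$ by adding a matched edge $rj$ and joining both $r$ and $j$ to both $a$ and $b$. Then $J$ is elementary. For $x,y\in V(F)$, the graph $J-x-y$ has a perfect matching exactly when $F-x-y$ does.

Every $x\in V(F)$ is inequivalent to $a$ or to $b$, so $J-r$ is factor-critical. Hence $\op{Visit}(r)$ on $J$ gives $I_r=\{r\}$ and $B_r=V(J)-r$, by Lemma~\ref{lem:nested}. One run now yields a spanning $H$. Its classes are those of $J$: vertices in one class share a barrier of $J^+$, and vertices in different classes share no barrier of $J$, by (s2).

Apply this to the subgraph induced by each elementary component. Delete the edges inside classes, which are exactly those not allowed, and apply it again.
\end{proof}

\section{Near-Linear-Time Algorithm for Tight Cut Decomposition}\label{sec:tight}
Splitting a \emph{piece} along a tight cut replaces it by its two contractions. The two contracted vertices are called twin \emph{markers}, and the pairs of twins are the edges of the output tree. Each piece inherits a perfect matching from $M$. Parallel edges do not affect which cuts are tight. We start from a matching covered graph with at least four vertices and proceed in three stages.

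\subsection{Barrier Cuts}
The canonical partition never has to be recomputed, by the following known fact (cf.~\cite[Section~5.2]{LP}).

\begin{Lem}\label{lem:inherit}
Let $T$ be a class of a matching covered graph $J$, and $K$ a component of $J-T$. Let $J_K$ arise by contracting $V(J)\setminus K$ to a marker $c$. The classes of $J_K$ are $\{c\}$ and the nonempty sets $S\cap K$, for $S$ a class of $J$.
\end{Lem}
\begin{proof}
$\{c\}$ is a class because $K$ is factor-critical. Let $x,y\in K$ be distinct. A perfect matching of $J-x-y$ has exactly one edge from $T$ to each component, so it induces one of $J_K-x-y$. Conversely, a perfect matching of $J_K-x-y$ has one edge $e$ at $c$. Complete it outside $K$ by a perfect matching of $J$ containing $e$.
\end{proof}

Initially the graph is one \emph{open} piece. Take its classes $S$ in turn, and treat each open piece $J$ in which $T=S\cap V(J)$ has at least two vertices. The cuts around the components $K$ of $J-T$ are tight by (F1). We split along those with $|K|>1$. The graphs $J_K$ are the new open pieces. What remains is a bipartite piece between $T$ and the contracted components, since $T$ spans no edge. By Lemma~\ref{lem:inherit}, the pieces still open at the end are bicritical.

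Each component of $J-T$ contains exactly one mate of a vertex of $T$. Search from these mates in lockstep until only one search is unfinished, and relabel the finished components. Then scan the edges at $T$, reattach them to the markers, and write down the bipartite piece. The cost is $O(\vol(T))$ plus a constant times the volume of the finished components.

An original vertex belongs to at most one set $T$, and its degree never grows. Each edge of $J$ passes to at most one open piece. A finished component has no more volume than the unfinished one, so at most two thirds of the edges of $J$ touch it. Thus each edge is charged $O(\log n)$ times. The stage takes $O(m\log n)$ time, and its pieces have total size $O(m)$.

\subsection{Bicritical Pieces}
Let $\{u,v\}$ separate a bicritical piece $J$ into nonempty sides $Z$ and $Z'$. Both are even, because $J-u-v$ has a perfect matching. The cut around $Z+u$ is odd and all its edges meet $u$ or $v$, so it is tight. Up to parallel edges, its contractions are
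\[
J[Z+u+v]+uv \text{ with marker } v,\qquad J[Z'+u+v]+uv \text{ with marker } u .
\]
Both are bicritical. Indeed, for $x,y\in Z+u+v$, a perfect matching of $J-x-y$ has zero or two edges leaving $Z'$, and two can be replaced by $uv$.

This is the split operation of Hopcroft and Tarjan~\cite{HT}, whose algorithm performs it exhaustively in linear time. No triangle arises, since all pieces have even order. After discarding the bundles of parallel edges, we obtain a tree of $3$-connected graphs in which neighbours share a pair of vertices. By (F3) these graphs are bricks.

To place the markers, root this tree and perform the splits from the top down. When a child is split off at $\{u,v\}$, its copy of $u$ takes the current name of the parent's $u$. The parent's $u$ and the child's $v$ become new twin markers. This takes constant time per split.

\subsection{Bipartite Pieces}
Let $D$ be the digraph of (F4). Suppose that $Z\neq\emptyset$, that $z\notin Z$, that $Z+z\neq V(D)$, and that every arc entering $Z$ has tail $z$. Then the vertices $x^\pm$, $x\in Z$, together with $z^+$, are one side of a tight cut. Its contractions correspond to $D/(Z+z)$ and $D/(V(D)\setminus Z)$. In both we call the contracted vertex $z$. The markers are $z^+$ in the first and $z^-$ in the second. A symmetric split applies if every arc leaving $Z$ has head $z$.

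Call a rooted digraph \emph{flat} if, after deleting any one vertex other than the root, the root still reaches all remaining vertices. Three rounds of splits suffice.

\emph{Round 1.} Choose a root. Split along $Z=\Dom(z)-z$ for every $z$ that is neither the root nor a leaf of the dominator tree. There is then one piece $D_z$ for each non-leaf $z$. Its vertices are the children $c$ of $z$, each standing for $\Dom(c)$, and its root $z$, standing for everything else. It is flat, since no child dominates another.

An arc $x\to y$ of $D$, where $y$ has parent $z$, has $x\in\Dom(z)$ and gives one arc into $y$ in $D_z$. The remaining arcs of $D_z$ have the form $c\to z$. Such an arc exists exactly when some arc goes from $\Dom(c)$ to a vertex outside $\Dom(z)-z$. The least and greatest preorder numbers of the heads of arcs from $\Dom(c)$ decide this. So one traversal of the dominator tree builds all pieces in linear time.

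\emph{Round 2.} Do the same in each piece, with the same root and all arcs reversed. The new pieces are flat in the reverse direction.

They also remain flat in the forward direction. Consider one split, where $Z$ avoids the root and all arcs leaving $Z$ have head $z$. In either contraction, deleting an uncontracted vertex other than the root is harmless, since contraction preserves reachability. In $D/(V(D)\setminus Z)$, the contracted vertex is the root. In $D/(Z+z)$, deleting a non-root $z$ is harmless too: a path that avoids $z$ and ends outside $Z$ never enters $Z$.

\emph{Round 3.} Each piece $D$, with root $\rho$, now has $D-y$ strongly connected for all $y\ne\rho$. Let $Y_1,\dots,Y_k$ be the strong components of $D-\rho$ in topological order. Split off $Y_1,\dots,Y_{k-1}$ in turn, with $z=\rho$. The pieces are the digraphs $D/(V(D)\setminus Y_i)$, and they are built together in linear time. Deleting the root of such a piece leaves $Y_i$. Deleting another vertex $y$ leaves a contraction of $D-y$. Both are strongly connected, so the pieces are braces by (F4).

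\begin{proof}[Proof of the Main Result]
Apply Proposition~\ref{prop:partition} and then the three stages. If $G$ is bipartite, its matching covered components are the strong components of its digraph, and only the last stage is needed.
\end{proof}

\section{Applications to P\'olya's Problem and Even Cycles}\label{sec:polya}
A \emph{trisector} of a brace $G$ is a set $X$ of four vertices, two of each colour, such that $G-X$ has at least three components. Partition these components into $k\ge3$ nonempty groups. Let $G_i$ be the subgraph induced by the $i$th group and $X$, with $X$ completed to a $4$-cycle. A graph is \emph{Pfaffian} if it has a Pfaffian orientation. We use the following known results, for simple graphs.

\begin{description}
\item[(P1)] \cite{VY,RST} A bipartite graph with a perfect matching is Pfaffian if and only if the braces of its matching covered components all are. Its Pfaffian orientations correspond, by a linear-time translation, to the weightings of the arcs of its digraph by $\mathbb Z_2$ in which every directed cycle is odd.
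\item[(P2)] \cite{RST,McC} The graphs $G_i$ are braces, and $G$ is Pfaffian if and only if they all are. A brace without a trisector is Pfaffian if and only if it is planar or the Heawood graph. All planar graphs are Pfaffian.
\item[(P3)] \cite{RST,McC} A Pfaffian brace with $n\ge4$ vertices has at most $2n-4$ edges and no subgraph $K_{2,3}$.
\item[(P4)] \cite{Lov} In a brace, a nonempty subset $Z$ of a colour class $A$ with $|Z|\le|A|-2$ has $|N(Z)|\ge|Z|+2$.
\end{description}

\subsection{Structure of Trisectors}
In this subsection and the next, $G$ is a Pfaffian brace with $n\ge6$ vertices and $m$ edges. By (P4), all degrees are at least three.

Let $Z$ be a connected set with $|Z|\ge2$. If $Z$ misses two vertices of each colour, then (P4), applied to both colours, gives $|N(Z)|\ge4$. If $Z$ misses at most one vertex of some colour, then all missing vertices of the other colour are in $N(Z)$. Therefore:
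\begin{equation}\label{eq:q}
|N(Z)|\le3\quad\Longrightarrow\quad Z\text{ meets every trisector and misses at most four vertices.}
\end{equation}

A vertex outside a trisector $X$ has \emph{at most one neighbour in $X$}, since otherwise some $G_i$ contains $K_{2,3}$. So each component of $G-X$ contains a cycle and has at least four vertices. By~\eqref{eq:q}, it is adjacent to all of $X$.

\begin{Lem}\label{lem:cross}
Let $(U,Y,U')$ partition $V(G)$, with $|Y|\le4$ and no edge between $U$ and $U'$. If a trisector $X$ meets both $U$ and $U'$, then $\min(|U|,|U'|)\le2$.
\end{Lem}
\begin{proof}
Every component of $G-X$ meets $Y$, so some component $C$ has exactly one vertex in $Y$. By symmetry, assume $C\cap U'\ne\emptyset$. A connected component of $C\cap U'$ has at most one neighbour outside $X$, so it is not a single vertex. By~\eqref{eq:q} it has three neighbours in $X\setminus U$. Thus $X\cap U$ is a single vertex $x$.

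Now let $C'$ be any component of $G-X$. At least two vertices of $Y$ lie in other components, so $C'\cap U$ has at most three neighbours. By~\eqref{eq:q} it spans no edge, and each of its vertices is adjacent to $x$ and to two vertices of $Y\cap C'$. At most one component contains two vertices of $Y$, and there is no $K_{2,3}$. Hence $|U|\le2$.
\end{proof}

In particular, a trisector meets only one component left by any other trisector.

\subsection{Listing Trisectors}
Call a component \emph{small} if its volume is at most $m$. All components left by a trisector, except possibly one, are small.

\begin{Lem}\label{lem:list}
Let $m>360$ and $\ell\ge\log m$. In $O(m\ell\log m)$ time, with failure probability at most $2^{-\ell}$, we can list all trisectors, each with the volume and the least vertex of every small component that it leaves.
\end{Lem}
\begin{proof}
Two vertices have at most two common neighbours, so six vertices have volume at most $n+30\le 2m/3+30$. Consequently,
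\begin{equation}\label{eq:big}
\text{a set that misses at most six vertices has volume more than }5m/4.
\end{equation}

Build a network with nodes $w_{\rm in},w_{\rm out}$ for each vertex $w$. It has unit arcs $w_{\rm in}\to w_{\rm out}$, and uncapacitated \emph{edge arcs} $w_{\rm out}\to w'_{\rm in}$ for adjacent $w,w'$. For each power $\Delta\le1.1m$ of $1.1$, perform $O(m\ell/\Delta)$ independent trials of the following kind.

\emph{A trial.} Pick a random edge $uv$, and use $u_{\rm out},v_{\rm out}$ as sources. Do the following four times: search the residual network until $\lceil1.1\Delta\rceil$ edge arcs have been scanned, choose one of them at random, and send a unit of flow to its tail. Then discard any circulation, so that the flow is a sum of paths.

Call a node set $R$ \emph{closed} if it contains the sources and no residual arc leaves it. Put $U(R)=\{w:w_{\rm out}\in R\}$. For closed $R$, the capacity leaving $R$ equals the net flow out of $R$, and it is at least $|N(U(R))|$. By~\eqref{eq:q} and~\eqref{eq:big}, none of the four searches gets stuck early.

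Now let $R$ be the smallest closed set, and repeat the following step. For the at most four vertices $y\in N(U(R))$, compute the closures of $R+y_{\rm out}$ in lockstep, one edge arc at a time. Replace $R$ by the first to finish, which is one with least $\vol(U(R))$. Stop when this volume would exceed $\min(\Delta,m)$. For every $R$ obtained, record $N(U(R))$, the volume of $U(R)$ and its least vertex. A trial costs $O(\Delta)$.

Each recorded $U(R)$ is connected. Indeed, a vertex joins it either as a neighbour of an earlier vertex or as a vertex of a flow path, whose initial part is then in $R$ too. So each record describes a component of $G-N(U(R))$.

\emph{Success of a trial.} Fix a trisector $X$ and a small component $C$, and let $\vol(C)\le\Delta\le1.1\vol(C)$. At least $\vol(C)/3$ edges lie inside $C$, so $uv$ is one of them with probability $\Omega(\Delta/m)$. Let $L$ consist of both nodes of each vertex of $C$ and the nodes $x_{\rm in}$, $x\in X$. Each unit of flow ends outside $L$ with conditional probability at least $1/11$. If all four do, then $L$ is closed. We claim that the trial then records $C$.

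Initially $R\subseteq L$. Suppose that $R\subseteq L$ and $U(R)\ne C$. Some candidate $y$ lies in $C$. Its closure stays in $L$, so it has volume at most $\vol(C)$. It suffices to show that the closure $R'$ of a candidate $y\in X$ has larger volume.

The set $U(R')$ contains $u,v,y$. Apply Lemma~\ref{lem:cross} to it and its neighbourhood. One possibility is that $U(R')$ misses at most six vertices, and then~\eqref{eq:big} applies. The other is $X\subseteq U(R')\cup N(U(R'))$. Then $x_{\rm in}\in R'$ for all $x\in X$, as their unit arcs are saturated. These four arcs exhaust the capacity leaving the closed set $R'\cap L$. Since $C$ is connected, $C+y\subseteq U(R')$. This proves the claim.

There are polynomially many pairs $(X,C)$, so all are recorded with the required probability. Radix sort the records. A set $X$ with two vertices of each colour is then a trisector exactly when it has two recorded components whose volumes, added to $\vol(X)$, sum to less than $2m$.
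\end{proof}

\subsection{Proof of Corollary~\ref{cor:polya}}
\emph{Recognition.} Compute the braces by the Main Result; they have $O(n)$ vertices in total. Reject if one violates the edge bound in (P3). Braces with at most $360$ edges are decided by brute force. To a larger brace $G$ apply Lemma~\ref{lem:list}, with $\ell=\Theta(\log n)$ for the original $n$. Assume for now that $G$ is Pfaffian and that the list is complete.

If some trisector leaves only small components, split there, with one group per component, and recurse. Otherwise each trisector $X$ leaves one large component. Let $Z(X)$ be the union of its small ones. For trisectors $X\ne Y$, let $C$ be the component of $G-X$ containing $Y\setminus X$. The components of $G-Y$ that avoid $X$ are adjacent to $Y\setminus X$, so they lie in $C$. If $C$ is small, this gives $Z(Y)\subsetneq Z(X)$; the same holds with $X,Y$ exchanged. In the remaining case, each trisector meets the large component of the other, and $Z(X)$ and $Z(Y)$ are disjoint.

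Take the trisectors $X$ by decreasing $\vol(Z(X))$, skipping those that contain a removed vertex. Remove $Z(X)$, complete $X$ to a $4$-cycle, and recurse on the graph $G_i$ of each small component. By the previous paragraph, this is a split as in (P2), in which the rest of the current graph is one group.

The final remainder has no trisector. To see this, let $Y$ be a trisector of a graph obtained by a split at $X$. A vertex outside $Y$ has at most one neighbour in $Y$, so the part $X\setminus Y$ of the $4$-cycle is connected or empty. Hence undoing the split merges no two components left by $Y$. A trisector of the remainder would thus be a trisector of $G$ with three surviving components. But each trisector of $G$ has lost a vertex or all but one of its components. It remains to test whether the remainder is planar or the Heawood graph.

In a brace with $m$ edges, the graph $G_i$ of a small component has at most $2m/3+4$ edges. So the recursion has depth $O(\log n)$. Splits preserve the sum of $|V(G_i)|-4$, so each level has size $O(n)$. The total time is $O(m+n\log^3n)$.

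On arbitrary input, we verify each split by exploring the removed components. We reject if a check or a final test fails, or if the time bound is exceeded. By (P2), acceptance is always correct. A Pfaffian input is rejected only if some list is incomplete, which has probability at most $1/n$.

\emph{Orientations and even cycles.} Treat each strong component $D$ separately, ignoring loops. Fix a spanning out-tree and a spanning in-tree with a common root. For an arc $e=(u,v)$ outside the out-tree, define a directed cycle $C_e$ as follows. Traverse $e$, follow the in-tree from $v$ to the first vertex that is an out-tree ancestor of $u$ (possibly $u$), and descend the out-tree to $u$. All these turning points are found in $O(m\log n)$ time: traverse the out-tree, keep the current ancestors marked, and query the nearest marked vertex in the in-tree~\cite{ST}.

Order the arcs outside the out-tree so that those of the in-tree come first, by increasing depth. Then $C_e$ uses only $e$, earlier arcs and out-tree arcs. So the $C_e$ form a basis of the cycle space over $\mathbb Z_2$. In this order, prefix sums along the in-tree give a weighting that is zero on the out-tree and makes every $C_e$ odd.

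If some weighting makes all directed cycles odd, then so does every weighting that is odd on the basis, since the two agree on all cycles. By (P1), this yields a Pfaffian orientation whenever one exists. It also shows that $D$ has no even cycle exactly when its bipartite graph is Pfaffian and every $C_e$ has odd length. \qed

\section{Related and Future Works}
Several of our ingredients have precursors besides~\cite{CR}. Depth-first searches that delay blossom steps were used by Gabow and Tarjan~\cite{GT}, by Gabow, Kaplan and Tarjan~\cite{GKT}, and by Babenko~\cite{Bab}. Carvalho and Cheriyan~\cite{CC} update the canonical partition along an ear decomposition, in $O(nm)$ total time. The stopping condition in Lemma~\ref{lem:run} reflects Kita's structure theory~\cite{Kita}.

The use of barriers followed by $2$-separations is the scheme of~\cite{ELP}. Two rounds of dominators appear in the work of Georgiadis, Italiano, Laura and Parotsidis on $2$-connectivity~\cite{GILP}. Lemma~\ref{lem:list} follows the approach of~\cite{CT,HLPS}, with the random augmentations of~\cite{FNS}. The results of~\cite{HLPS} concern minimum separators, which trisectors are not when there are vertices of degree three. Testing a basis of directed cycles is an idea of Seymour and Thomassen~\cite{SeT}. The local search in the appendix adapts one of Chechik et al.~\cite{CHI}.

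We leave open whether the general decomposition admits linear time, and whether Corollary~\ref{cor:polya} holds deterministically. Randomness is used only in Lemma~\ref{lem:list}.

\section{Conclusion}
Once one perfect matching is known, the bricks and braces of a graph cost only a polylogarithmic factor more than reading it. This removes a quadratic step from any algorithm that begins by reducing to bricks and braces.

\appendix
\section{Proof of Proposition~\ref{prop:ds}}\label{app}
For a class $S$ and $t\in S$, let $K_t$ be the component of $H-S$ containing $\mu(t)$. Put $\lambda_S(x)=t$ for $x\in K_t$, and $\lambda_S(e)=t$ for an edge $e$ with an end in $K_t$. Let $D_S$ be the digraph on $S$ with an arc $s\to t$ for each edge between $s$ and $K_t$. An edge inside $S$ counts as a loop at both ends, so out-degrees in $D_S$ equal degrees in $H$.

$D_S$ is strongly connected. Otherwise some nonempty proper subset has no entering arc. By (F1), no allowed edge would leave the union of that subset and its components $K_t$.

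\subsection{How the Classes Change}
\begin{Lem}\label{lem:link}
Under $\op{Link}(u,v)$, a class that does not separate $u$ and $v$ is unchanged, and so are its components. Suppose instead that $u\in K_a$ and $v\in K_b$, with $a\ne b$ in $S$. Add to $D_S$ a root $\rho$ with arcs to $a$ and $b$. Then $S$ splits into the sets $\Dom(z)$, for $z$ a child of $\rho$ in the dominator tree. The components left by $\Dom(z)$ are the old $K_t$ for $t\in\Dom(z)-z$, and one more containing all other vertices outside $\Dom(z)$.
\end{Lem}
\begin{proof}
Adding an edge keeps $H$ elementary and can only refine the classes. A non-separating class remains a barrier, which gives the first claim.

Let $x,y\in S$ be distinct. They become inequivalent exactly when $H-x-y-u-v$ has a perfect matching. By factor-criticality, this means that $S-x-y$ can be matched to the components other than $K_a,K_b$. Such a matching is a bijection $S-x-y\to S-a-b$ along arcs of $D_S$. Iterating it from $a$ and $b$ gives two disjoint paths from $\{a,b\}$ to $\{x,y\}$. Conversely, two such paths and the loops of $M$ give a bijection. By Menger's theorem, the paths exist exactly when $x$ and $y$ have no common dominator in $S$. In particular, $a$ and $b$ become inequivalent.

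For $t\in\Dom(z)-z$, all arcs into $t$ come from $\Dom(z)$, so $K_t$ remains a component. By (F2) there is exactly one further component.
\end{proof}

Now consider $\op{Path}$, adding $u,x_1,\dots,x_{2k},v$, where $u$ and $v$ lie in classes $P\ne Q$. As $uv$ is allowed, so are all the new edges, and $H$ stays elementary. The set $P\cup\{x_2,x_4,\dots\}$ is a barrier: it leaves the old components and the singletons $x_1,x_3,\dots$. Symmetrically, $Q\cup\{x_1,x_3,\dots\}$ is a barrier. Every other class remains a barrier, with the new vertices joining the component of $uv$. Inequivalent old vertices remain inequivalent, so these barriers are the new classes.

When a class splits, a part of largest volume keeps the identifier, and the other parts receive the next unused integers. In both operations, old vertices that share a component of $H-S$ continue to share one for each class arising from $S$. By Lemma~\ref{lem:link}, one part of a split class does not separate two vertices of another. This proves the persistence of $\approx$.

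For a split, let $\delta$ be the total volume of the parts with new identifiers. The potential $\sum_S\vol(S)\log_2\vol(S)$ falls by at least $\delta$ in a split, and rises by $O(\log n)$ per new edge. Hence
\begin{equation}\label{eq:delta}
\textstyle\sum\delta=O(h\log n).
\end{equation}

\subsection{Splitting a Class}
For each identifier we keep a union--find structure of \emph{tokens}, with one set for each component $K_t$. The set stores $t$ and the number of edges between $S$ and $K_t$. Each such edge holds a token of that set. An arc of $D_S$ can thus be followed in $O(\log n)$ time.

\begin{Lem}
Given $S,a,b$, the split can be performed in $O(\delta\log n)$ time.
\end{Lem}
\begin{proof}
Try $\Delta=1,2,4,\dots$ while $\Delta\le\vol(S)/4$. Run a depth-first search from $\rho$ until it has scanned $2\Delta+1$ arcs of $D_S$. Call a vertex \emph{heavy} if more than $\Delta$ of these arcs have their tail in its subtree. The heavy vertices form a path from $\rho$; let $c$ be the last. If $c=\rho$, the attempt fails.

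Otherwise give all vertices of $S$ capacity one, and send a unit of flow along the tree path through $c$. A residual search from $\rho$ finds the cut vertex nearest to $\rho$. This is the child $z$ of $\rho$ that dominates $c$, and the search scans the arcs out of exactly $R=S\setminus\Dom(z)$. Abort if it scans more than $\Delta$ of them. If it finishes, then $\Dom(z)$ is the largest part.

An attempt with $\Delta\ge\delta$ succeeds. Let $\Dom(z)$ be the largest part. Its visited vertices are search-tree descendants of $z$, and at most $\Delta$ arcs have their tail outside it. So $z$ is heavy, and $c$ is a descendant of $z$. If $c\notin\Dom(z)$, then no descendant of $c$ is in $\Dom(z)$, and $c$ is not heavy. Hence $c\in\Dom(z)$.

After a success, compute the dominators with $\Dom(z)$ contracted to $z$. An arc $z\to t$, for $t\in R$, is present exactly when the counter of $t$ exceeds its number of arcs from $R$. If no attempt succeeds, then $\vol(S)=O(\delta)$, and we compute the dominators directly.

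Finally, unite the tokens of $R$ with that of $z$. Create tokens for the new classes, and update the edge tokens and counters. All this is done by scanning the edges at $R$.
\end{proof}

\subsection{Finding the Separating Classes}
Maintain a closed walk through all vertices of $H$. It starts as the first edge traversed twice. $\op{Path}$ splices in the detour $u,x_1,\dots,x_{2k},\dots,x_1,u$. Each edge occurs at most twice, and each edge of the walk joins different classes. Positions can be compared in constant time~\cite{DS}. Each vertex $x$ remembers one occurrence $e_x$ of an edge entering it.

Take a complete binary tree of depth $O(\log n)$ whose leaves are the identifiers, creating nodes on demand. When an occurrence becomes incident with the class of identifier $i$, \emph{mark} it at leaf $i$ and at all its ancestors. Marks are never removed. By~\eqref{eq:delta}, there are $O(h\log^2n)$ of them. Each node $\nu$ keeps its marked occurrences in a search tree.

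Let $g_\nu(e)$ be the last occurrence marked at $\nu$ that is cyclically at or before $e$. The walk after $g_\nu(e)$, up to $e$, avoids all classes below $\nu$. Therefore
\[
\lambda_S(e)=\lambda_S(g_\nu(e))\quad\text{for every class $S$ below $\nu$.}
\]
A mark at a leaf stores the token of its edge. The token remains valid, because the components of one identifier only merge and grow. So $\lambda_S(x)=\lambda_S(e_x)$ is computable in $O(\log n)$ time for any $x\notin S$. This supplies $a$ and $b$ for a split, and the tokens of new edges.

Each node also keeps a union--find structure on its marks. The invariant is that marks in one set have equal $\lambda_S$ for every class $S$ below the node. We perform unions only at \emph{complete} nodes, those whose identifiers have all been issued. Later operations then preserve the invariant.

To find the classes separating $u$ and $v$, call a node \emph{plain} if it is complete and neither of their classes is below it. Traverse the tree from the root, as follows.
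\begin{itemize}
\item At a leaf whose class $S$ contains neither vertex, report $S$ if $\lambda_S(u)\ne\lambda_S(v)$.
\item At a plain inner node $\nu$ where $g_\nu(e_u)$ and $g_\nu(e_v)$ are in one set, return.
\item At any other inner node, visit its existing children. If the node is plain and nothing was reported below it, unite the two sets.
\end{itemize}
By the invariant, exactly the separating classes are reported. $\op{Test}$ stops at the first report. $\op{Link}$ collects all reports and splits those classes. Each split issues a new identifier, so there are $O(h+q)$ reports in total.

A node whose children are visited is either not plain, or an ancestor of a reported leaf, or the site of a union. The first two kinds contribute $O(\log n)$ nodes per traversal and per report. The unions are at most as many as the marks. Each visit and each mark costs $O(\log n)$, for a total of $O(h\log^3n+q\log^2n)$. Together with~\eqref{eq:delta}, this proves Proposition~\ref{prop:ds}. \qed

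\end{document}
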